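\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\hQ}{\hat Q}
\newcommand{\E}{\mathbb{E}_\xi}
\newcommand{\Fe}{\mathbb{F}_\eps}
\newcommand{\Le}{\mathbb{L}_\eps}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bydef}{\stackrel{\mbox{\tiny def}}{=}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Nonexistence of small resonant solitary waves in dispersive PDEs and nonlocal equations on $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

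\begin{abstract}
A small solitary wave in resonance with linear waves is expected to radiate, and hence not to exist as a localized solution. The radiation is exponentially small, and rigorous proofs have relied on one-dimensional techniques. We prove this nonexistence principle on $\R^d$, for a general Fourier multiplier and every subcritical integer power nonlinearity. The result covers the waves which are bounded in the long wave scaling and have less than twice the mass of the ground state. No symmetry of the wave and no analyticity of the symbol are assumed, and there is no Stokes constant to verify. We also determine, up to constant factors, the smallest residual of a localized function near the ground state. The proof combines sharp bounds on the Fourier transform of the ground state with a positivity argument in frequency space. We give applications to Schr\"odinger equations with third or fourth order dispersion in dimensions two and three, and to the Whitham equation with weak surface tension.
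\end{abstract}

\begin{center}
{\bf\small Key words.} {\small Solitary waves, Embedded solitons, Cherenkov radiation, Exponential asymptotics, Fourier analysis}

{\bf\small Mathematics Subject Classification (2020)}\\
{\small 35C08 $\cdot$ 35B25 $\cdot$ 35Q55 $\cdot$ 35Q53 $\cdot$ 35S30}
\end{center}

\section{Introduction}

We are interested in small localized solutions of equations of the form
\begin{equation}\label{eq:u}
m(-i\nabla)u+\eps^2u=N(u),\qquad x\in\R^d,\quad 0<\eps\ll1 .
\end{equation}
Here $m$ is a real symbol with $m(\zeta)=|\zeta|^2+O(|\zeta|^3)$ at the origin, and $N$ is a power of integer degree $p\ge2$. Equation \eqref{eq:u} governs long traveling waves of Korteweg-de Vries type. It also governs envelope solitons of $i\psi_t=\omega(-i\nabla)\psi-|\psi|^2\psi$. Indeed, if $\nabla^2\omega(\zeta_*)$ is positive definite, then a wave with carrier $\zeta_*$ moving at the group velocity solves \eqref{eq:u} with
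\[
m(\zeta)=\omega(\zeta_*+\zeta)-\omega(\zeta_*)-\nabla\omega(\zeta_*)\cdot\zeta ,
\]
up to a linear change of variables.

Let $\alpha\bydef 2/(p-1)$ and write $u(x)=\eps^\alpha U(\eps x)$. Then \eqref{eq:u} becomes
\begin{equation}\label{eq:U}
\Fe(U)\bydef\Le U-N(U)=0,\qquad\text{where $\Le$ has symbol}\quad l_\eps(\xi)\bydef1+\eps^{-2}m(\eps\xi).
\end{equation}
The formal limit of \eqref{eq:U} as $\eps\to0$ is
\begin{equation}\label{eq:NLS}
(1-\Delta)U=N(U),
\end{equation}
which has a positive radial solution $Q$, the \emph{ground state}. Whether $Q$ persists depends on the \emph{resonant set}
\[
Z\bydef\{\zeta\in\R^d\setminus\{0\}:\ m(\zeta)=0\}.
\]
If $Z$ is empty, persistence follows from the implicit function theorem (see \cite{CHS,SW} and Remark \ref{rem:exist}). If $Z$ is not empty, the wave is in resonance with linear waves of frequency $|\xi|\sim1/\eps$. The Cherenkov criterion, a standard rule in the physics literature \cite{AK,ZK}, then predicts that it radiates and that no localized solution survives. Our goal is to prove this prediction.

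\subsection{Radiation beyond all orders}

Since $Q$ is analytic, the radiation is exponentially small in $\eps$, and \eqref{eq:U} can be solved up to an error smaller than every power of $\eps$. Resonance alone does not rule out exact solutions. For instance, the Hirota equation \cite{Hirota} has resonant solitons of every small amplitude. Such waves are called \emph{embedded solitons}, and we refer to \cite{Boyd,CMYK} for surveys. One therefore has to show that an exponentially small quantity is not zero, although all orders of perturbation theory contribute to its leading coefficient, the Stokes constant.

This constant has been computed formally and numerically by Pomeau, Ramani and Grammaticos \cite{PRG} for the fifth order KdV equation, and by Wai, Chen and Lee \cite{WCL} for the Schr\"odinger equation with third order dispersion. Akylas and Yang \cite{AY} carried out such computations in frequency space, where they lead to a Volterra equation. In several dimensions, Karpman and Shagalov \cite{Karpman,KS} predicted and observed numerically that fourth order dispersion of the resonant sign makes self-focused waves radiate.

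Rigorous nonexistence was proved for the fifth order KdV equation in \cite{AM,Eckhaus,HM}. Other fourth order ODEs are treated in \cite{BGP,TP}, and a general theory for reversible ODEs is given by Lombardi \cite{Lombardi}. Sun \cite{Sun} handled water waves with Bond number close to $1/3$. Gomide, Guardia, Seara and Zeng \cite{GGSZ} treated small Klein-Gordon breathers, under the generic condition that a Stokes constant is nonzero. All these works concern waves which are localized in a single space variable, and they view that variable as a time.

Much less is known outside of this setting. For the nonlocal Whitham equation with weak surface tension, Johnson and Wright \cite{JW} constructed waves with a periodic tail which is small beyond all orders, but their theorem does not say whether the tail vanishes. For fourth order equations in $d\ge2$, slowly decaying solutions of Helmholtz type are constructed in \cite{BCM}. To our knowledge, the non-persistence of $Q$ has not been proved for any resonant equation \eqref{eq:u} with $d\ge2$, nor for general symbols when $d=1$.

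\subsection{Nonexistence and size of the obstruction}

A localized solution of \eqref{eq:U} requires the Fourier transform of $N(U)$ to vanish on the zeros of $l_\eps$. The crudest way of measuring this obstruction is to replace $U$ by $Q$, which leads to the positive number
\begin{equation}\label{eq:Gamma}
\Gamma_\eps\bydef\Big(\int_{\{l_\eps<0\}}|\widehat{Q^p}(\xi)|^2\,d\xi\Big)^{1/2}.
\end{equation}
We show that $\Gamma_\eps$ always gives the correct order. The following is a simplified version of Theorems \ref{th:residual} and \ref{th:mass}, which also cover $p=2$.

\begin{theorem}\label{th:intro}
Suppose that Assumptions \ref{ass:1}, \ref{ass:2} and \ref{ass:3} below hold, and that $p\ge3$. Let $s>d/2$, $A>0$ and $0<\mathfrak m<2\|Q\|_2^2$. Then the following holds for all small $\eps>0$.
\begin{enumerate}
\item Equation \eqref{eq:U} has no nonzero solution with $\|U\|_{H^s}\le A$ and $\|U\|_2^2\le\mathfrak m$.
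\item If $A$ is large and $\delta>0$ is small, there are $c,C>0$ independent of $\eps$ such that
\[
c\,\Gamma_\eps\le\inf\big\{\|\jp{x}\Fe(U)\|_2:\ \|U\|_{H^s}\le A,\ \|U-Q\|_\infty\le\delta\big\}\le C\,\Gamma_\eps .
\]
\end{enumerate}
\end{theorem}

For a radial symbol, $\Gamma_\eps$ is of order $\eps^{-\alpha-1}e^{-Rk/\eps}$, where $k$ is the smallest resonant wave number and $R$ is the half-width of the strip of analyticity of $Q$.

The proof has two parts. First, we remove the frequencies at which $l_\eps$ is negative or close to changing sign, and we solve the remaining equation exactly. The solution $Q_\eps$ has a nonnegative Fourier transform. Hence no cancellation can occur in the Fourier transform of $N(Q_\eps)$, which turns out to be comparable to $\widehat{Q^p}$ up to the resonance. Second, we compare an arbitrary localized $U$ with $Q_\eps$ through a resolvent estimate. This estimate gains a factor $\eps$, so the difference $U-Q_\eps$ is too small to cancel the radiation of $Q_\eps$.

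Section \ref{sec:setting} contains the assumptions and the required properties of the ground state. The function $Q_\eps$ is constructed in Section \ref{sec:approx}, and the main theorems are proved in Section \ref{sec:main}. Section \ref{sec:appl} is devoted to applications.

\section{Setting of the problem}\label{sec:setting}

\subsection{Notation and assumptions}

We write $\jp{x}=(1+|x|^2)^{1/2}$ and $\hat f(\xi)=(2\pi)^{-d}\int f(x)e^{-ix\cdot\xi}dx$, so that $\widehat{fg}=\hat f*\hat g$. The space $L^2=L^2(\R^d)$ carries the real inner product $(f,g)=\Re\int f\bar g$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $\eps$ and of the variables involved, and $a\asymp b$ means $a\lesssim b\lesssim a$. The parameter $\eps$ is always taken small enough. For $U\in L^2\cap L^\infty$, the residual $\Fe(U)$ is defined through its Fourier transform, and its norms may be infinite.

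\begin{assumption}\label{ass:1}
The symbol $m:\R^d\to\R$ is smooth and $m(\zeta)=|\zeta|^2+O(|\zeta|^3)$ as $\zeta\to0$. The integer $p\ge2$ satisfies $(d-2)p<d+2$. If $p$ is odd, $U$ is complex valued and $N(U)=|U|^{p-1}U$. If $p$ is even, $U$ is real valued, $N(U)=U^p$ and $m$ is even.
\end{assumption}

\begin{assumption}\label{ass:2}
For every $a>0$ there is $c_a>0$ such that
\[
|m(\zeta)|+|\nabla m(\zeta)|\ge c_a\big(1+|\nabla^2m(\zeta)|\big)\qquad\text{for all }|\zeta|\ge a.
\]
\end{assumption}

\begin{assumption}\label{ass:3}
The resonant set $Z$ is not empty.
\end{assumption}

\begin{remark}
On bounded sets, Assumption \ref{ass:2} only says that $\nabla m\ne0$ on $Z$. The hypersurface $Z$ may be unbounded or disconnected, and its curvature may vanish.
\end{remark}

For $1\le j\le d$ and $n\in\mathbb Z$, let $S_{j,n}=\{x:\ n\le x_j<n+1\}$. We measure localization by
\[
\|w\|_Y^2\bydef\sum_{j,n}\|w\|_{L^\infty(S_{j,n})}^2,\qquad [U]\bydef\Big(\sum_{j,n}\|U\|_{L^\infty(S_{j,n})}^{p-1}\Big)^{1/(p-1)}.
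\]
Summing the Sobolev inequality over unit cubes gives $\|w\|_Y\lesssim\|w\|_{H^s}$ for $s>d/2$. In particular, $[U]\lesssim\|U\|_{H^s}$ when $p\ge3$.

Finally, we set
\[
k\bydef\min_{\zeta\in Z}|\zeta|>0,\qquad\rho\bydef\frac k\eps,\qquad\rho_*\bydef\rho+\eps^{-1/5},\qquad B\bydef\{\xi:\ |\xi|\le\rho_*\}.
\]
We have $m>0$ for $0<|\zeta|<k$ and $\nabla m\neq0$ on $Z$, so $m(\zeta)\gtrsim|\zeta|^2(k-|\zeta|)$ for $|\zeta|\le k$. Consequently,
\begin{equation}\label{eq:symbol}
\begin{gathered}
l_\eps\ge1\ \text{ for }|\xi|\le\rho,\qquad l_\eps\asymp\jp\xi^2\ \text{ for }|\xi|\le\tfrac34\rho,\qquad\eps l_\eps\gtrsim\rho-|\xi|\ \text{ for }\tfrac12\rho\le|\xi|\le\rho,\\
|\nabla l_\eps|\lesssim|\xi|\ \text{ and }\ |\nabla^2l_\eps|\lesssim1\ \text{ for }|\xi|\le2\rho .
\end{gathered}
\end{equation}

\subsection{Properties of the ground state}

We use the following classical facts \cite{CGNT,GNN,Kwong,Weinstein}.
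\begin{itemize}
\item[(Q1)] $Q$ is positive, radial and real analytic, and all its derivatives are $O(e^{-|x|/2})$. Every nonzero nonnegative $H^1$ solution of \eqref{eq:NLS} is a translate of $Q$.
\item[(Q2)] For real $v$ we have $\|v\|_{H^1}^2\ge\|Q\|_{p+1}^{p-1}\|v\|_{p+1}^2$, with equality exactly for the multiples of the translates of $Q$.
\item[(Q3)] The kernel of the real-linear operator $1-\Delta-N'(Q)$ is spanned by $\partial_1Q,\dots,\partial_dQ$, together with $iQ$ when $p$ is odd. We denote these functions by $\Phi_j$.
\end{itemize}
Note that each $\hat\Phi_j$ is purely imaginary. The next lemma is also standard.

\begin{lemma}\label{lem:gap}
A nonzero solution $U\in H^1\cap L^\infty$ of \eqref{eq:NLS} with $\|U\|_2^2<2\|Q\|_2^2$ is a translate of $Q$, multiplied by a constant phase if $p$ is odd.
\end{lemma}

\begin{proof}
If $p$ is even, then $U=(1-\Delta)^{-1}U^p\ge0$ and (Q1) applies. Let $p$ be odd. If the values of $U$ lie on a single ray, then (Q1) applies again. Otherwise some $v=\Re(e^{-i\theta}U)$ changes sign. We test $(1-\Delta)v=|U|^{p-1}v$ against the positive and negative parts of $v$. By (Q2) and H\"older's inequality, $\int_{\{\pm v>0\}}|U|^{p+1}\ge\int Q^{p+1}$. By the Pohozaev identities, the ratio $\|U\|_2^2/\int|U|^{p+1}$ is the same for all solutions. Hence $\|U\|_2^2\ge2\|Q\|_2^2$.
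\end{proof}

We now determine the size of $\hQ$. Its positivity comes from replacing $\hQ$ by $|\hQ|$, an argument used in \cite{BLSS}. Let $\nu\bydef(d+1)/2$.

\begin{prop}\label{prop:Qhat}
There is $R\in(0,\infty)$ such that $\hQ(\xi)\asymp\jp\xi^{\alpha-\nu}e^{-R|\xi|}$ and $|\nabla\hQ|\lesssim\hQ$ on $\R^d$.
\end{prop}

\begin{proof}
\emph{Step 1: positivity.} Let $Q^\sharp$ be the real radial function with Fourier transform $|\hQ|$. It has the same $H^1$ norm as $Q$. Writing the integrals as convolutions, we see that $\int(Q^\sharp)^{p+1}\ge\int Q^{p+1}$. Since $Q^\sharp(0)>0$, (Q2) gives $Q^\sharp=Q$. Thus $\hQ\ge0$. As $\hQ(0)>0$ and $\jp\xi^2\hQ=\hQ^{*p}$, we get $\hQ>0$ everywhere.

\emph{Step 2: the strip of analyticity.} The profile $q(z)=\int e^{iz\xi_1}\hQ(\xi)\,d\xi$ satisfies $Q(x)=q(|x|)$ and
\begin{equation}\label{eq:ode}
q''+\frac{d-1}zq'=q-q^p .
\end{equation}
Let $R$ be the supremum of the $y$ for which $\varphi(y)=\int\cosh(y\xi_1)\hQ\,d\xi$ is finite. Since $q$ is analytic at $0$ and $\hQ\ge0$, we have $R>0$, the function $q$ is holomorphic for $|\Im z|<R$, and $iR$ is a singular point if $R<\infty$ \cite[Theorem 7.1.1]{Lukacs}. Moreover $|q(x+iy)|\le q(iy)=\varphi(y)$.

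On $[0,R)$ we have $\varphi''+(d-1)\varphi'/y=\varphi^p-\varphi$. Since $\varphi''$ is positive and increasing, $\varphi(0)>1$ and $\varphi'/y\le\varphi''$. Hence $\varphi''\gtrsim\varphi^p$, and so $\varphi'^2\gtrsim\varphi^{p+1}-\varphi(0)^{p+1}$. Integrating, we find $R<\infty$ and
\begin{equation}\label{eq:KO}
|q(x+iy)|\le\varphi(y)\lesssim(R-y)^{-\alpha},\qquad0\le y<R.
\end{equation}
For large real $x$, the data $(q(x),q'(x))$ are $O(e^{-|x|/2})$. By continuous dependence in \eqref{eq:ode}, $q$ extends to the disk $|z-x|\le2R$ and is $O(e^{-|x|/2})$ there.

\emph{Step 3: the singularities.} Let $z_0=x_0+iR$ be a singular point, and put $q_s(\zeta)=s^\alpha q(z_0-is\zeta)$ for small $s>0$. Since $p\alpha=\alpha+2$,
\[
q_s''=q_s^p-s^2q_s+\frac{i(d-1)s}{z_0-is\zeta}\,q_s' .
\]
By \eqref{eq:KO} and Montel's theorem, every sequence $s\to0$ has a subsequence along which $q_s$ converges on $\{\Re\zeta>0\}$. The limit solves $v''=v^p$ and satisfies $|v|\lesssim(\Re\zeta)^{-\alpha}$, so $v'^2=\frac2{p+1}v^{p+1}$. Thus either $v=0$, or $v=c(\zeta-\zeta_0)^{-\alpha}$ with $\Re\zeta_0\le0$ and $c^{p-1}=\alpha(\alpha+1)$.

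If $v=0$ or $\zeta_0\neq0$, then $v$ is holomorphic near the segment $[0,1]$. By continuous dependence the same is true of some $q_s$, which is impossible because $z_0$ is singular. Hence $v=c\zeta^{-\alpha}$. With $c_0=(\alpha(\alpha+1))^{1/(p-1)}$, we conclude that $(R-y)^\alpha|q(x_0+iy)|\to c_0$ as $y\to R$.

This holds in particular for $x_0=0$, so $|q(x_0+iy)|/\varphi(y)\to1$. In other words, the variance of $e^{ix_0\xi_1}$ under the probability measure $e^{-y\xi_1}\hQ\,d\xi/\varphi(y)$ tends to zero. The same then holds for $e^{inx_0\xi_1}$, and therefore $|q(nx_0+iy)|\to\infty$ for every integer $n$. By the end of Step 2, this forces $x_0=0$.

So $iR$ is the only singular point on the line $\Im z=R$. There $q_s(1)>0$, and hence $q_s\to c_0\zeta^{-\alpha}$. Continuous dependence extends $q_s$ and this convergence to $\frac12\le|\zeta|\le2$, $|\arg\zeta|\le\frac{3\pi}4$. Consequently $q$ continues to a sector, with
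\begin{equation}\label{eq:sector}
q(iR-i\zeta)=(c_0+o(1))\,\zeta^{-\alpha}\qquad\text{as }\zeta\to0,\quad|\arg\zeta|\le\tfrac{3\pi}4 .
\end{equation}

\emph{Step 4: the Fourier transform.} For $n\ge-\frac12$ and $t>0$, let
\[
I_n(t)\bydef t^{-n}\int_0^\infty q(r)J_n(tr)r^{n+1}dr=\frac{t^{-n}}2\int_{\R+i0}q(z)H^{(1)}_n(tz)z^{n+1}dz .
\]
By Steps 2 and 3, we can move the contour up to $\Im z=R+\sigma$ for a small $\sigma>0$, except for a notch passing below $iR$. In the variable $z=iR-i\zeta$, the notch consists of the rays $\arg\zeta=\pm\frac{3\pi}4$ joined by an arc of radius $1/t$. On this contour,
\[
H_n^{(1)}(tz)=\Big(\frac2{\pi tz}\Big)^{1/2}e^{itz-i\frac\pi2(n+\frac12)}\big(1+O(1/t)\big).
\]
The horizontal parts contribute $O(e^{-(R+\sigma)t})$. On the notch we use \eqref{eq:sector}, dominated convergence in the variable $t\zeta$, and Hankel's formula $\frac1{2\pi i}\int\zeta^{-\alpha}e^{t\zeta}d\zeta=t^{\alpha-1}/\Gamma(\alpha)$. This gives
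\[
I_n(t)\sim C_n\,t^{\alpha-n-3/2}e^{-Rt}\quad\text{as }t\to\infty,\qquad C_n>0 .
\]
Now $\hQ(\xi)=(2\pi)^{-d/2}I_{d/2-1}(|\xi|)$ and $I_n'(t)=-tI_{n+1}(t)$. Together with Step 1, this proves both claims.
\end{proof}

\subsection{Some estimates in frequency space}

Let $P\bydef\widehat{Q^p}=\hQ^{*p}=\jp\xi^2\hQ$. Given $\xi\in\R^d$, we put a probability measure on the splittings $\xi=\eta_1+\dots+\eta_p$ by
\[
\E[\phi]\bydef\frac1{P(\xi)}\int\phi(\eta_1,\dots,\eta_p)\,\hQ(\eta_1)\cdots\hQ(\eta_p)\,d\eta_1\cdots d\eta_{p-1}.
\]
It is symmetric in the $\eta_j$. We also define
\[
D\bydef|\eta_1|+\dots+|\eta_p|-|\xi|\ge0,\qquad\kappa_j\bydef\frac{\jp{\eta_j}}{\jp{\xi-\eta_j}} ,
\]
and we note that $\jp{\eta_j}\le\jp\xi+D\le(1+D)\jp\xi$.

\begin{lemma}\label{lem:split}
\begin{enumerate}
\item[(i)] $\E\big[e^{RD/2}(1+\kappa_j^{7/4})\big]\lesssim1$ for all $\xi$ and $j$.
\item[(ii)] For large $|\xi|$, the event that $\frac1{2p}|\xi|\le|\eta_j|\le\frac23|\xi|$ for all $j$ has probability $\gtrsim1$.
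\end{enumerate}
\end{lemma}

\begin{proof}
For $a>0$, let $W_a=\jp\xi^{a-\nu}e^{-R|\xi|/2}$. The Fourier transform $\mathcal G_a$ of $(R^2/4+|x|^2)^{-a}$ is a Bessel kernel. It is positive, integrable, and comparable to $W_a$ for $|\xi|\ge1$ \cite{AS}. Hence $W_a\asymp\mathcal G_a*\one_{\{|\xi|\le1\}}$. Since $\mathcal G_a*\mathcal G_b=\mathcal G_{a+b}$, we obtain $W_a*W_b\asymp W_{a+b}$ for all $a,b>0$.

By Proposition \ref{prop:Qhat}, $e^{RD/2}\prod\hQ(\eta_j)\asymp e^{-R|\xi|/2}\prod W_\alpha(\eta_j)$. Using $(p-1)\alpha=2$, we get for $\gamma\in\{0,\frac74\}$
\[
P(\xi)\,\E[e^{RD/2}\kappa_1^\gamma]\asymp e^{-R|\xi|/2}(W_{\alpha+\gamma}*W_{2-\gamma})(\xi)\asymp P(\xi).
\]
This is (i). For (ii), restrict $\eta_1,\dots,\eta_{p-1}$ to the cylinder with center $\xi/p$, axis parallel to $\xi$, length $|\xi|/(10p^2)$ and radius $|\xi|^{1/2}$. Its volume is comparable to $|\xi|^\nu$. On this set the event holds and $D\lesssim1$. The integral over it is therefore comparable to $|\xi|^{(p-1)\nu+p(\alpha-\nu)}e^{-R|\xi|}\asymp P(\xi)$.
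\end{proof}

Next we relate $\Gamma_\eps$ to the layers
\[
\Sigma_\sigma\bydef\{\xi\in B:\ |\xi|\ge\rho/2,\ |\eps l_\eps(\xi)|\le\sigma\}.
\]

\begin{lemma}\label{lem:Gamma}
\begin{enumerate}
\item[(i)] $\eps^{(d-1)/4}\lesssim\eps^{\alpha+1}e^{Rk/\eps}\,\Gamma_\eps\lesssim1$. The upper bound is attained, up to a constant, if $m$ is radial.
\item[(ii)] $\|P\|_{L^2(|\xi|\ge\rho_*-2)}=o(\eps^p\,\Gamma_\eps)$.
\item[(iii)] $\|P\|_{L^2(\Sigma_2)}\lesssim\Gamma_\eps\lesssim\sigma^{-1/2}\|P\|_{L^2(\Sigma_\sigma)}$ for $0<\sigma\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $P\asymp\jp\xi^{\alpha+2-\nu}e^{-R|\xi|}$, so $P$ changes by a bounded factor over bounded distances. The upper bound in (i) follows from $\{l_\eps<0\}\subset\{|\xi|>\rho\}$.

Let $k\omega\in Z$ with $|\omega|=1$. Since $m\ge0$ on the ball of radius $k$, we have $\nabla m(k\omega)=-c\,\omega$ with $c>0$. For $\xi=(\rho+s)\omega+\xi'$ with $\xi'\perp\omega$ and $|\xi|\le2\rho$, Taylor's formula gives
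\[
\eps l_\eps(\xi)\le\eps-cs+C\eps(s^2+|\xi'|^2).
\]
If $s_0$ is a large constant, this is negative for $s_0\le s\le s_0+1$ and $|\xi'|\le\eps^{-1/2}$. On that cylinder $|\xi|=\rho+O(1)$, which gives the lower bound. If $m$ is radial, then $l_\eps<0$ on the whole shell $s_0\le|\xi|-\rho\le s_0+1$. This proves (i). Claim (ii) follows, because $e^{-R\eps^{-1/5}}$ is smaller than every power of $\eps$.

If $\xi\in\Sigma_2$, then $|m(\eps\xi)|\lesssim\eps$, so $|\nabla(\eps l_\eps)(\xi)|\gtrsim1$ by Assumption \ref{ass:2}. The Hessian of $\eps l_\eps$ is $O(\eps)$ nearby. Hence $\{l_\eps<0\}$ contains a unit ball at bounded distance from $\xi$, and
\[
P(\xi)^2\lesssim\int_{|\eta-\xi|\le C}\one_{\{l_\eps(\eta)<0\}}P(\eta)^2d\eta .
\]
Integrating in $\xi$ gives the first inequality of (iii).

For the second one, consider a ray from the origin which meets $\{l_\eps<0\}\cap B$, and let $t\in(\rho,\rho_*]$ be the first zero of $l_\eps$ on it. In polar coordinates this ray contributes $\lesssim P(t)^2t^{d-1}$ to $\Gamma_\eps^2$. By \eqref{eq:symbol}, a segment $[t-c\sigma,t]$ of the ray lies in $\Sigma_\sigma$. We integrate over these rays. The other rays are negligible by (ii).
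\end{proof}

\section{An approximate solution with nonnegative Fourier transform}\label{sec:approx}

In this section we work with functions $U$ whose Fourier transform $G$ is real. When $p$ is even, all functions of $\xi$ are also taken even. The Fourier transform of $N(U)$ is then
\[
\mathcal N(G)\bydef G^{*p}\quad(p\text{ even}),\qquad\mathcal N(G)\bydef G^{*\frac{p+1}2}*G(-\,\cdot)^{*\frac{p-1}2}\quad(p\text{ odd}).
\]
All majorants below are even functions, so the reflections play no role in the estimates. If $v_e$ and $v_o$ denote the even and odd parts of $v$, the derivative of $\jp\xi^{-2}\mathcal N$ at $\hQ$ is
\[
Kv\bydef\jp\xi^{-2}\,\hQ^{*(p-1)}*(p\,v_e+v_o).
\]
Given a small $\mu>0$, we write $\tau=\tau(\xi)\bydef\mu\jp\xi$ and define
\[
\psi_e\bydef\cosh\tau-1,\qquad\psi_o\bydef\sinh\tau,\qquad\|v\|_\mu\bydef\max\Big\{\Big\|\frac{v_e}{\psi_e\hQ}\Big\|_\infty,\Big\|\frac{v_o}{\psi_o\hQ}\Big\|_\infty\Big\}.
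\]
Let $X_\mu$ be the corresponding Banach space of real functions. Observe that
\begin{equation}\label{eq:psi}
\psi_e+\psi_o=e^\tau-1\le\min(1,\tau)e^\tau,\qquad\min(1,\tau)^2e^\tau\asymp\psi_e\le\psi_o .
\end{equation}

We first invert $I-K$. We separate a block of low frequencies from a tail which satisfies Gershgorin's row condition. This is a known device for infinite matrices \cite{FL}, and it is applied to linearizations at localized solutions in \cite{Cadiot}. Here the row condition is obtained by using $\hQ$ itself as a weight.

\begin{lemma}\label{lem:inverse}
For small $\mu$, the operators $K$ and $(I-K)^{-1}$ are bounded on $X_\mu$, uniformly in $\mu$.
\end{lemma}

\begin{proof}
The operator $K$ preserves parity. Its weighted row sums at $\xi$ are
\[
\theta_e(\xi)=p\,\E[\psi_e(\eta_1)]/\psi_e(\xi)\qquad\text{and}\qquad\theta_o(\xi)=\E[\psi_o(\eta_1)]/\psi_o(\xi).
\]
The functions $(\cosh\tau-1)/\tau^2=\int_0^1(1-s)\cosh(s\tau)ds$ and $\sinh\tau/\tau=\int_0^1\cosh(s\tau)ds$ are increasing, with logarithmic derivative at most $1$. Using also the symmetry of $\E$, we get
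\[
\theta_e\le\jp\xi^{-2}\,\E\Big[e^{\mu D}\sum_j\jp{\eta_j}^2\Big],\qquad\theta_o\le\frac1{p\jp\xi}\,\E\Big[e^{\mu D}\sum_j\jp{\eta_j}\Big].
\]
Now $\sum\jp{\eta_j}\le|\xi|+D+p$ and $\sum\jp{\eta_j}^2\le(|\xi|+D+p)^2-2\jp{\eta_1}\jp{\eta_2}$. By Lemma \ref{lem:split}(i), both row sums are bounded. By Lemma \ref{lem:split}(ii), $\E[\jp{\eta_1}\jp{\eta_2}]\gtrsim\jp\xi^2$ for large $|\xi|$. For such $\xi$ we obtain
\[
\theta_e\le1-c+C\mu+C/\jp\xi,\qquad\theta_o\le1/p+C\mu+C/\jp\xi .
\]
Let $\pi$ be the multiplication by $\one_{\{|\xi|>n_0\}}$. For $n_0$ large and $\mu$ small, $\pi K$ has norm at most some fixed $\theta<1$ on $X_\mu$. Increasing $n_0$, the same holds on $L^2$.

On real functions in $L^2$, the operator $K$ is compact. Moreover $I-K$ is injective by (Q3), since the $\hat\Phi_j$ are imaginary. So $I-K$ is invertible there.

Let $f$ be even with $|f|\le\mu^{-2}\psi_e\hQ$, or odd with $|f|\le\mu^{-1}\psi_o\hQ$. These majorants are bounded in $L^2$ and comparable to $1$ on $\{|\xi|\le n_0\}$, uniformly in $\mu$. The $L^2$ solution of $v=Kv+f$ satisfies $\|Kv\|_\infty\lesssim\|v\|_2\lesssim1$. Hence $(I-\pi)v$ is bounded by a constant times the majorant. Finally,
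\[
\pi v=(I-\pi K)^{-1}\pi\big(f+K(I-\pi)v\big),
\]
and the Neumann series converges both in $L^2$ and in $X_\mu$. This gives the same bound for $\pi v$.
\end{proof}

We now remove the resonant frequencies. Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. Define
\[
\chi(\xi)\bydef\begin{cases}1,&|\xi|\le\rho/2,\\ \vartheta(\eps l_\eps(\xi))\,\vartheta(\rho_*-|\xi|),&|\xi|>\rho/2,\end{cases}
\qquad M\bydef\frac\chi{l_\eps},\qquad\beta(\xi)\bydef\frac1{\eps\,(1+(\rho-|\xi|)_+)},
\]
with $M=0$ where $\chi=0$. By \eqref{eq:symbol}, $\chi$ is smooth, equals $1$ for $|\xi|\le\frac34\rho$, vanishes for $|\xi|\ge\rho_*-1$, and satisfies $|\nabla\chi|\lesssim1$. On its support, $l_\eps\gtrsim\jp\xi^2/\beta$ and $|\nabla l_\eps|\lesssim l_\eps$. Therefore
\begin{equation}\label{eq:M}
M\ge0,\qquad M+|\nabla M|\lesssim\beta\jp\xi^{-2},\qquad1\lesssim\beta\lesssim\min(\jp\xi,\eps^{-1}).
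\end{equation}
The factor $\beta$ is large near the resonance. The next lemma shows that convolution absorbs it.

\begin{lemma}\label{lem:beta}
Let $\Omega=(1+D)^2\prod_j\beta(\eta_j)$. For $\xi\in B$, $0<\mu\le\min(1,R/4)$ and $\Lambda\ge1$, we have
\begin{align}
\E\big[\Omega\,e^{\mu\sum_j\jp{\eta_j}}\big]&\lesssim e^{\mu\jp\xi},\label{eq:betaa}\\
\E\big[\Omega\,\one_{\{\mu\jp{\eta_1}\ge\Lambda\}}e^{\mu\jp{\eta_1}}\big]&\lesssim\Lambda^{-1/2}e^{\mu\jp\xi},\label{eq:betab}
\end{align}
with constants independent of $\mu$ and $\Lambda$.
\end{lemma}

\begin{proof}
Note that $\beta(\eta)\lesssim1$ for $|\eta|\le\frac34\rho$. Let $\eta_i$ have the largest modulus. If $j\ne i$ and $|\eta_j|>\frac34\rho$, then $D\ge\rho/4$. Hence $\beta(\eta_j)\lesssim1+D$ for all $j\neq i$.

Put $t=1+(\rho-|\eta_i|)_+$, so that $1\le t\lesssim1/\eps$. Since $|\xi-\eta_i|\le D+|\xi|-|\eta_i|$, we have $\jp{\xi-\eta_i}\le D+\eps^{-1/5}+t$. It follows that
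\[
\jp{\xi-\eta_i}^{5/4}/t\lesssim\eps^{-1/4}(1+D)^{5/4}.
\]
When $|\eta_i|>\frac34\rho$, this gives $\beta(\eta_i)\lesssim(1+D)^{5/4}\kappa_i^{5/4}$. In all cases,
\[
\Omega\,e^{\mu D}\lesssim e^{RD/2}\Big(1+\sum_j\kappa_j^{5/4}\Big).
\]
Now \eqref{eq:betaa} follows from $\sum\jp{\eta_j}\le\jp\xi+D+p$ and Lemma \ref{lem:split}(i). For \eqref{eq:betab}, we use $\jp{\eta_1}\le\jp\xi+D+2-\jp{\xi-\eta_1}$. If $\mu\jp{\eta_1}\ge\Lambda$, then
\[
e^{-\mu\jp{\xi-\eta_1}}\le(\mu\jp{\xi-\eta_1})^{-1/2}\le\Lambda^{-1/2}\kappa_1^{1/2}.
\]
Since $\kappa_1^{1/2}(1+\sum\kappa_j^{5/4})\lesssim1+\sum\kappa_j^{7/4}$, Lemma \ref{lem:split}(i) applies again.
\end{proof}

We can now solve the truncated equation.

\begin{prop}\label{prop:G}
For small $\eps$ there is a Lipschitz function $G\ge0$ such that $G=MF$, where $F=\mathcal N(G)$. It satisfies $\|G-\hQ\|_1\lesssim\eps$ and
\[
|G|+|\nabla G|\lesssim\beta\hQ\ \text{ on }\R^d,\qquad F\asymp P\ \text{ and }\ |\nabla F|\lesssim P\ \text{ on }B .
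\]
\end{prop}

\begin{proof}
Let $\lambda$ be large, and set $\mu=\lambda\eps$ and $r=\lambda^{-1/2}$. In Steps 1 and 2 the implicit constants do not depend on $\lambda$, provided that $\eps$ is small in terms of $\lambda$.

\emph{Step 1: existence.} Let $b=\jp\xi^2M$. Given $v$ with $\|v\|_\mu\le r$, put $g=\hQ+v$ and write $bg=\hQ+y_0+y_1$, where
\[
y_0=v+\one_{\{\tau\le\sqrt\lambda\}}(b-1)g,\qquad y_1=\one_{\{\tau>\sqrt\lambda\}}(b-1)g .
\]
We solve the equation
\begin{equation}\label{eq:fix}
(I-K)v=K(y_0-v)+\one_B\big(\jp\xi^{-2}\mathcal N(bg)-\hQ-Ky_0\big).
\end{equation}
On $B$ it says that $\jp\xi^2g=\mathcal N(bg)$. As $M$ is supported in $B$, the function $G=bg$ then satisfies $G=M\mathcal N(G)$.

If $\tau\le\sqrt\lambda$, then $\eps\jp\xi=\tau/\lambda\le r\min(1,\tau)$. There $l_\eps=\jp\xi^2+\eps m_3(\xi)+O(\eps^2|\xi|^4)$, where $m_3$ is a homogeneous cubic polynomial. So the odd part of $b-1$ is $O(\tau/\lambda)$ and its even part is $O(\tau^2/\lambda^2)$. Since $\tau\le\psi_o$, $\tau^2\le2\psi_e$ and $\min(1,\tau)\psi_o\lesssim\psi_e$, we obtain
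\[
\|y_0-v\|_\mu\lesssim\lambda^{-1}+r\|v\|_\mu\lesssim r^2 .
\]
If $\tau>\sqrt\lambda$, then $|g|\lesssim re^\tau\hQ$ and $|b-1|\lesssim\beta$. Together with \eqref{eq:psi}, this yields
\begin{equation}\label{eq:y}
|y_0|+|y_1|\lesssim r\beta\min(1,\tau)\,e^\tau\hQ\qquad\text{on }\R^d .
\end{equation}
We expand the last bracket in \eqref{eq:fix}. Each term contains either at least two factors among $y_0,y_1$, or one factor $y_1$ and $p-1$ factors $\hQ$. We use
\[
\min(1,\tau(\eta_j))\le(1+D)\min(1,\tau(\xi)),
\]
whose left side equals $1$ on the support of $y_1$. On $B$, the terms of the first kind are $\lesssim r^2\psi_e\hQ$ by \eqref{eq:betaa}. Those of the second kind are $\lesssim r^{3/2}\psi_e\hQ$ by \eqref{eq:betab} with $\Lambda=\sqrt\lambda$.

By Lemma \ref{lem:inverse}, \eqref{eq:fix} therefore reads $v=\mathcal T(v)$, with $\|\mathcal T(v)\|_\mu\lesssim r^{3/2}$ on the ball of radius $r$. The map $\mathcal T$ is a polynomial of degree at most $p$. Its restrictions to lines are polynomials of one variable, whose coefficients are controlled by their supremum. Hence $\mathcal T$ has Lipschitz constant $\lesssim r^{1/2}$ on the ball of radius $r/2$. For large $\lambda$ it is a contraction of that ball. Its fixed point satisfies
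\begin{equation}\label{eq:g}
|g-\hQ|\le r(e^\tau-1)\hQ .
\end{equation}
The function $F=\mathcal N(G)$ is continuous, and $|F|\le e^\tau P$ on $B$.

\emph{Step 2: derivatives.} For $0<|a|\le1$, let $\delta_af=|a|^{-1}(f(\cdot+a)-f)$ and
\[
n_a=\sup_B\frac{|\delta_aF|}{e^\tau P}<\infty .
\]
We have $\delta_aG=M\delta_aF+F(\cdot+a)\delta_aM$, and $\xi+a\in B$ whenever $\delta_aM(\xi)\ne0$. Hence $|\delta_aG|\lesssim(1+n_a)\beta e^\tau\hQ$ by \eqref{eq:M}. Since $|\delta_a\hQ|\lesssim\hQ$, the function $y=G-\hQ$ obeys the same bound.

We expand $F=\mathcal N(\hQ+y)$. In each term containing a factor $\hQ$, we let $\delta_a$ act on that factor. In the one remaining term we let it act on a factor $y$, and we bound the other factors by \eqref{eq:y}. Then \eqref{eq:betaa} gives $n_a\le C+Cr(1+n_a)$, so $n_a\lesssim1$ for large $\lambda$.

We now fix $\lambda$ and allow constants to depend on it. Then $\tau\lesssim1$ on $B$, and all the upper bounds in the statement follow. The bound $\|G-\hQ\|_1\lesssim\eps$ comes from \eqref{eq:y}.

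\emph{Step 3: positivity.} By \eqref{eq:g}, $g\ge\hQ/2$ where $\tau\le1$. Let $g_-$ be the negative part of $g$, let $\Lambda\ge1$, and put
\[
n=\sup_B\frac{g_-}{e^{\Lambda\tau}\hQ}<\infty .
\]
Since $b\ge0$, we have $G_-\lesssim n\,\one_{\{\tau\ge1\}}\beta e^{\Lambda\tau}\hQ$. Also $|G|\lesssim\beta\hQ$. A product of real numbers can only be negative if one of its factors is. We apply this inside the convolution $\jp\xi^2g=\mathcal N(G)$, and we use \eqref{eq:betab} with $\Lambda\mu$ in place of $\mu$. The result is $n\le C\Lambda^{-1/2}n$, with $C$ independent of $\Lambda$ once $\eps$ is small. Choosing $\Lambda$ large gives $n=0$. Thus $G\ge0$.

\emph{Step 4: the lower bound.} We have $F\ge P/2$ for $|\xi|\le1/(2\mu)$. Suppose that $F\gtrsim P$ for $|\xi|\le t$, where $1/(2\mu)\le t\le\frac34\rho$. Then $G=F/l_\eps\gtrsim\hQ$ on that ball by \eqref{eq:symbol}. Since $G\ge0$ everywhere, Lemma \ref{lem:split}(ii) gives $F\gtrsim P$ for $t\le|\xi|\le\frac32t$. We iterate $t\mapsto\min(\frac32t,\frac34\rho)$. After a number of steps independent of $\eps$, we obtain $F\gtrsim P$ for $|\xi|\le\frac98\rho$, and this ball contains $B$.
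\end{proof}

Let $Q_\eps$ be the function with Fourier transform $G$, and let $h_\eps\bydef\Fe(Q_\eps)$. Then
\begin{equation}\label{eq:h}
\hat h_\eps=-(1-\chi)F .
\end{equation}

\begin{lemma}\label{lem:Qeps}
We have $\|Q_\eps-Q\|_\infty\lesssim\eps$, and $\|Q_\eps\|_{H^s}+[Q_\eps]\lesssim1$ for every $s$. Moreover $\|\jp xh_\eps\|_2\lesssim\Gamma_\eps$.
\end{lemma}

\begin{proof}
The first bound follows from $\|G-\hQ\|_1\lesssim\eps$. Since $|G|+|\nabla G|\lesssim\jp\xi\hQ$, the functions $Q_\eps$ and $x_jQ_\eps$ are bounded in every $H^s$, hence in $Y$. By the Cauchy-Schwarz inequality, $\sum_{j,n}\|Q_\eps\|_{L^\infty(S_{j,n})}\lesssim1$. This bounds $[Q_\eps]$.

On $\{|\xi|\le\rho_*-2\}$, the function $\hat h_\eps$ is supported in $\{l_\eps<0\}\cup\Sigma_2$ and $|\hat h_\eps|+|\nabla\hat h_\eps|\lesssim P$. On all of $\R^d$ we have $|G|+|\nabla G|\lesssim\eps^{-1}\hQ$, and hence $|\hat h_\eps|+|\nabla\hat h_\eps|\lesssim\eps^{-p}P$. Lemma \ref{lem:Gamma}(ii) and (iii) give $\|\hat h_\eps\|_{H^1}\lesssim\Gamma_\eps$.
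\end{proof}

\section{Lower bound on the residual and nonexistence}\label{sec:main}

In this section we show that no localized function near $Q$ has a residual of smaller order than $Q_\eps$. We need two linear estimates. The first is a limiting absorption estimate in the style of Agmon and H\"ormander \cite[Chapter 14]{Hormander}, in which we keep track of $\eps$.

\begin{lemma}\label{lem:LAP}
Let $V\in L^2$ satisfy $\Le V=f$, where $f=\sum_iw_ig_i$ is a finite sum with $\|w_i\|_Y<\infty$ and $g_i\in L^2$. Then, for every $w$ with $\|w\|_Y<\infty$,
\[
\big\|w\big(V-(1-\Delta)^{-1}f\big)\big\|_2\lesssim\eps\,\|w\|_Y\sum_i\|w_i\|_Y\|g_i\|_2 .
\]
\end{lemma}

\begin{proof}
By Assumption \ref{ass:2}, the zeros of $l_\eps$ form a hypersurface, which has measure zero. Hence $V=\lim_{\gamma\downarrow0}(\Le+i\gamma)^{-1}f$ in $L^2$. Let $0<\gamma\le\eps$ and $E=(l_\eps+i\gamma)^{-1}-\jp\xi^{-2}$. It suffices to show that $wE(-i\nabla)w_i$ has norm $\lesssim\eps\|w\|_Y\|w_i\|_Y$ on $L^2$.

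Fix $a_0>0$ such that $m(\zeta)\ge|\zeta|^2/2$ for $|\zeta|\le2a_0$. For $n\in\mathbb Z^d$, let $\phi_n=\phi(\cdot-n)$ be smooth, real and supported in the cube $C_n=n+(-1,1)^d$, with $\sum\phi_n^2=1$. If $C_n$ meets $\{\eps|\xi|\le a_0\}$, then $|E|\lesssim\eps$ on $C_n$, because $l_\eps\ge\jp\xi^2/2$ and $|l_\eps-\jp\xi^2|\lesssim\eps|\xi|^3$. The same bound holds on any other cube on which $|\eps l_\eps|\ge1$. We call the remaining cubes resonant.

A resonant cube contains a point $\xi_*$ with $|m(\eps\xi_*)|\le2\eps$. Thus $a=|\nabla m(\eps\xi_*)|\gtrsim1$. By Assumption \ref{ass:2}, the gradient of $\log(|m|+|\nabla m|)$ is bounded for $|\zeta|\ge a_0/2$. So $|\nabla^2l_\eps|\lesssim a$ within any fixed distance of $\xi_*$, and there is $j=j(n)$ with $|\partial_jl_\eps|\asymp a/\eps$ in that region.

Write $\xi=(\xi_j,\xi')$. Since $|l_\eps|\lesssim a/\eps$ on $C_n$, each line in the direction $\xi_j$ which meets $C_n$ contains a zero $\xi_j=z(\xi')$ of $l_\eps$ at bounded distance. Let $s(\xi')$ be the value of $\partial_jl_\eps$ at this zero. By Taylor's formula,
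\[
E_n\bydef\big(s(\xi')(\xi_j-z(\xi'))+i\gamma\big)^{-1}
\]
differs from $(l_\eps+i\gamma)^{-1}$ by $O(\eps^2)$ on $C_n$. We set $E_n=0$ on the lines which miss $C_n$. Then
\[
E=\sum_{n\text{ resonant}}\phi_n^2E_n+O(\eps).
\]
The remainder is harmless, since $\|w\|_\infty\le\|w\|_Y$. For fixed $\xi'$, the multiplier $E_n$ acts in $x_j$ by convolution with a kernel bounded by $1/|s(\xi')|\lesssim\eps$. By Plancherel's identity in $x'$, it maps $L^1_{x_j}L^2_{x'}$ to $L^\infty_{x_j}L^2_{x'}$ with norm $\lesssim\eps$.

By duality and the Cauchy-Schwarz inequality in $n$, it remains to prove that, for each $j$ and $g\in L^2$,
\[
\Big(\sum_n\|\phi_n(-i\nabla)(wg)\|^2_{L^1_{x_j}L^2_{x'}}\Big)^{1/2}\lesssim\|w\|_Y\|g\|_2 .
\]
Let $f_\ell=\one_{S_{j,\ell}}wg$. Then $\|\phi_n(-i\nabla)f_\ell\|_{L^1_{x_j}L^2_{x'}}\lesssim\|\jp{x_j-\ell}\phi_n(-i\nabla)f_\ell\|_2$. By Plancherel's identity, the squares of the right side have sum over $n$ at most $C\|\jp{x_j-\ell}f_\ell\|_2^2\lesssim\|f_\ell\|_2^2$. Finally, $\sum_\ell\|f_\ell\|_2\le\|w\|_Y\|g\|_2$.
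\end{proof}

The second estimate concerns the size of a Fourier transform on the resonant frequencies. We measure it by the seminorm
\[
\|f\|_{\rm res}\bydef\limsup_{\sigma\downarrow0}\sigma^{-1/2}\|\hat f\|_{L^2(\Sigma_\sigma)} .
\]

\begin{lemma}\label{lem:trace}
For $V,g\in L^2$ we have
\[
\|\Le V\|_{\rm res}=0,\qquad\|wg\|_{\rm res}\lesssim\|w\|_Y\|g\|_2,\qquad\|h_\eps\|_{\rm res}\gtrsim\Gamma_\eps .
\]
\end{lemma}

\begin{proof}
The first claim holds because $|l_\eps|\le\sigma/\eps$ on $\Sigma_\sigma$.

Cover $Z\cap\{|\zeta|\le2k\}$ by finitely many open cubes, on each of which some $|\partial_jm|$ is bounded below. Their dilates by $1/\eps$ cover $\Sigma_\sigma$ for $\sigma\le1$. In such a dilate, every line in the direction $\xi_j$ meets $\Sigma_\sigma$ in a set of length $\lesssim\sigma$. For $f=wg$, Minkowski's inequality then gives
\[
\sigma^{-1}\int_{\Sigma_\sigma}|\hat f|^2\lesssim\sum_j\int\sup_{\xi_j}|\hat f|^2d\xi'\lesssim\sum_j\|f\|^2_{L^1_{x_j}L^2_{x'}}\le\|w\|_Y^2\|g\|_2^2 .
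\]
Lastly, $\chi=0$ on $\Sigma_1$, so $|\hat h_\eps|=F\gtrsim P$ there by \eqref{eq:h} and Proposition \ref{prop:G}. The third claim follows from Lemma \ref{lem:Gamma}(iii).
\end{proof}

Combining these lemmas, we obtain our main estimate.

\begin{theorem}\label{th:residual}
Under Assumptions \ref{ass:1}, \ref{ass:2} and \ref{ass:3}, there is $\delta>0$ with the following property. For every $A>0$ there are $\eps_0,c>0$ such that, if $0<\eps<\eps_0$ and $U\in L^2$ satisfies $\|U-Q\|_\infty\le\delta$ and $[U]\le A$, then
\[
\|\jp x\Fe(U)\|_2\ge c\,\Gamma_\eps>0 .
\]
In particular, $U$ does not solve \eqref{eq:U}. The order $\Gamma_\eps$ is attained by $U=Q_\eps$.
\end{theorem}

\begin{proof}
The last sentence is Lemma \ref{lem:Qeps}. For the lower bound, we may assume that $\mathcal R=\|\jp x\Fe(U)\|_2$ is finite.

The Gram matrix of the $\Phi_j$ is invertible. By the implicit function theorem, we can arrange that $(U,\Phi_j)=0$ for all $j$, through a translation of size $O(\delta)$ and, if $p$ is odd, a phase rotation of size $O(\delta)$. This changes $\delta$, $A$ and $\mathcal R$ by bounded factors. Since $G$ is real, we also have $(Q_\eps,\Phi_j)=0$. Thus $V=U-Q_\eps\in L^2$ is orthogonal to all $\Phi_j$, and
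\begin{equation}\label{eq:V}
\Le V=f\bydef\mathcal VV+\Fe(U)-h_\eps,\qquad\mathcal V\bydef\int_0^1N'(Q_\eps+tV)\,dt .
\end{equation}
Let $w=(|U|^{p-1}+|Q_\eps|^{p-1}+\jp x^{-2})^{1/2}$. Then $\|w\|_\infty\lesssim1$ and $\|w\|_Y\le C_A$, where $C_A$ denotes constants which may depend on $A$. Pointwise, $|\mathcal V|\lesssim w^2$ and $|\mathcal V-N'(Q)|\lesssim\delta+\eps$.

Write $V=V_0+V_1$ with $V_0=(1-\Delta)^{-1}f$. Since $\|\jp x^{-1}\|_Y<\infty$, Lemmas \ref{lem:LAP} and \ref{lem:Qeps} give
\begin{equation}\label{eq:V1}
\|wV_1\|_2\le C_A\,\eps\,\big(\|wV\|_2+\mathcal R+\Gamma_\eps\big).
\end{equation}
The other part satisfies
\[
V_0-(1-\Delta)^{-1}N'(Q)V_0=(1-\Delta)^{-1}\big((\mathcal V-N'(Q))V_0+\mathcal VV_1+\Fe(U)-h_\eps\big).
\]
The operator on the left is a compact perturbation of the identity on $L^2$, and its kernel is spanned by the $\Phi_j$. We have $|(V_0,\Phi_j)|=|(V_1,\Phi_j)|\lesssim\|wV_1\|_2$. Moreover $\hat h_\eps$ vanishes for $|\xi|\le\rho/2$. Hence
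\[
\|V_0\|_2\lesssim(\delta+\eps)\|V_0\|_2+\|wV_1\|_2+\mathcal R+\eps^2\Gamma_\eps ,
\]
with a constant independent of $A$. We fix $\delta$ so small that the first term can be absorbed. Combining the result with \eqref{eq:V1} and taking $\eps_0$ small in terms of $A$, we get
\[
\|wV\|_2\le C_A(\mathcal R+\eps\,\Gamma_\eps).
\]
Finally, we apply Lemma \ref{lem:trace} to \eqref{eq:V}:
\[
\Gamma_\eps\lesssim\|h_\eps\|_{\rm res}\le\|\mathcal VV\|_{\rm res}+\|\Fe(U)\|_{\rm res}\le C_A(\mathcal R+\eps\,\Gamma_\eps).
\]
For small $\eps$ the last term is absorbed, which proves the theorem.
\end{proof}

Closeness to $Q$ can now be replaced by a bound on the mass.

\begin{theorem}\label{th:mass}
Suppose that Assumptions \ref{ass:1}, \ref{ass:2} and \ref{ass:3} hold. Let $s>d/2$, $A>0$ and $0<\mathfrak m<2\|Q\|_2^2$. For all small $\eps$, the only solution of \eqref{eq:U} with $\|U\|_{H^s}+[U]\le A$ and $\|U\|_2^2\le\mathfrak m$ is $U=0$.
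\end{theorem}

\begin{proof}
Suppose that $U_n\neq0$ are such solutions, with $\eps_n\to0$. Lemma \ref{lem:LAP} with $w=|U_n|^{(p-1)/2}$ and $f=N(U_n)$ gives
\[
\|wU_n\|_2\le\big(\|U_n\|_\infty^{p-1}+C_A\eps_n\big)\|wU_n\|_2 .
\]
Hence $\liminf\|U_n\|_\infty\ge1$. Any sequence of translates of the $U_n$ has a subsequence which converges weakly in $H^s$ and locally uniformly. Testing \eqref{eq:U} against functions with Fourier transform in $C_c^\infty$, we see that the limit solves \eqref{eq:NLS}. In particular it lies in $H^2$.

By Lemma \ref{lem:gap}, after extraction, translations and phase rotations, we may assume that $U_n\to Q$ locally uniformly. If the convergence were not uniform, there would be points $x_n\to\infty$ with $|U_n(x_n)|\gtrsim1$ along a subsequence. Translating by $x_n$ would give a second nonzero limit, again of mass $\|Q\|_2^2$. Then $\mathfrak m\ge2\|Q\|_2^2$, which is false. So $\|U_n-Q\|_\infty\to0$, in contradiction with Theorem \ref{th:residual}.
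\end{proof}

Since $[U]\lesssim\|U\|_{H^s}$ for $p\ge3$, Theorem \ref{th:intro} follows from these two theorems and Lemma \ref{lem:Qeps}.

\begin{remark}\label{rem:exist}
Assumption \ref{ass:3} is necessary. Suppose that $Z$ is empty. Then $m$ has a positive lower bound outside any neighborhood of the origin, since by Assumption \ref{ass:2} a very small value would force a sign change nearby. Hence $1/l_\eps\to\jp\xi^{-2}$ uniformly. By (Q3), the implicit function theorem applies to $U=\Le^{-1}N(U)$ among $H^s$ functions with real Fourier transform, as in \cite{CHS,SW}. Thus, under Assumptions \ref{ass:1} and \ref{ass:2}, the ground state persists if and only if $Z$ is empty.
\end{remark}

\begin{remark}
We make no claim about waves with several humps or about excited states. The radiation of two humps can cancel, and two-humped embedded solitons have been computed for third order dispersion on the line \cite{YA}. This suggests that the threshold $2\|Q\|_2^2$ is optimal in general, but we do not prove it.
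\end{remark}

\section{Applications}\label{sec:appl}

In each example it is enough to check the assumptions on the symbol.

\subsection{The Schr\"odinger equation with fourth order dispersion}

Consider the equation studied by Karpman and Shagalov \cite{Karpman,KS}, with the resonant sign of the fourth order term:
\[
i\psi_t+\Delta\psi+\Delta^2\psi+|\psi|^2\psi=0,\qquad x\in\R^d,\quad d\le3 .
\]
A standing wave $\psi=\eps e^{i\eps^2t}U(\eps x)$ corresponds to a solution of
\begin{equation}\label{eq:4NLS}
\eps^2\Delta^2U+\Delta U-U+|U|^2U=0 .
\end{equation}

\begin{theorem}\label{th:4NLS}
Let $A>0$ and $0<\mathfrak m<2\|Q\|_2^2$. For small $\eps$, equation \eqref{eq:4NLS} has no nonzero solution with $\|U\|_{H^2}\le A$ and $\|U\|_2^2\le\mathfrak m$. The smallest residual near $Q$, in the sense of Theorem \ref{th:intro}, is of order $\eps^{-2}e^{-R/\eps}$.
\end{theorem}

\begin{proof}
Here $m(\zeta)=|\zeta|^2-|\zeta|^4$. The set $Z$ is the unit sphere, $\nabla m\neq0$ on $Z$, and $|m|$ dominates $1+|\nabla^2m|$ at infinity. We apply Theorem \ref{th:intro} and Lemma \ref{lem:Gamma}(i) with $\alpha=k=1$.
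\end{proof}

The same symbol with $p=2$ describes traveling waves of the fifth order Zakharov-Kuznetsov equation $u_t+\partial_{x_1}(\Delta u+\Delta^2u+u^2)=0$. Theorems \ref{th:residual} and \ref{th:mass} apply to it for $d\le5$, with $\Gamma_\eps\asymp\eps^{-3}e^{-R/\eps}$.

\subsection{The Schr\"odinger equation with third order dispersion}

Optical pulses subject to diffraction and third order dispersion are modeled by
\[
i\psi_t+\Delta\psi-i\partial_{x_1}^3\psi+|\psi|^2\psi=0,\qquad x\in\R^d,\quad d\le3 .
\]
The same ansatz leads to
\begin{equation}\label{eq:3NLS}
-i\eps\,\partial_{x_1}^3U+\Delta U-U+|U|^2U=0 .
\end{equation}
In this case the symbol is not even, and $Z$ is unbounded when $d\ge2$.

\begin{theorem}
The nonexistence statement of Theorem \ref{th:4NLS} holds for \eqref{eq:3NLS}. The smallest residual near $Q$ is of order $\eps^{(d-9)/4}e^{-R/\eps}$.
\end{theorem}

\begin{proof}
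Here $m(\zeta)=|\zeta|^2+\zeta_1^3$. Its only nonzero critical point is $(-\frac23,0,\dots,0)$, where $m=\frac4{27}$. At infinity, $|\nabla m|\gtrsim|\zeta|\gtrsim1+|\nabla^2m|$. So Assumption \ref{ass:2} holds. The set $Z$ contains $(-1,0,\dots,0)$ and lies in $\{\zeta_1\le-1\}$. Thus $k=1$ and Theorem \ref{th:intro} applies.

Moreover $\{l_\eps<0\}\subset\{\xi_1<-\rho\}$. This half-space meets the sphere of radius $\rho+t$ in a cap of area $\lesssim((\rho+t)t)^{(d-1)/2}$. Integrating $P^2$ in $t$ shows that $\Gamma_\eps$ has the order of the lower bound in Lemma \ref{lem:Gamma}(i).
\end{proof}

\subsection{The Whitham equation with weak surface tension}

Let $0<T<\frac13$ be the Bond number. Traveling waves of the gravity-capillary Whitham equation solve
\[
(m_T(-i\partial_x)-c)\,w+w^2=0,\qquad m_T(\zeta)=\Big((1+T\zeta^2)\frac{\tanh\zeta}\zeta\Big)^{1/2}.
\]
Put $\gamma_T=(1-3T)/6$ and $c=1+\gamma_T\eps^2$. Johnson and Wright \cite{JW} proved that for small $\eps$ there is a solution
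\[
w_\eps(x)=\gamma_T\eps^2Q(\eps x)+\mathcal C_\eps(\eps x)+\mathcal P_\eps(x),\qquad Q(x)=\tfrac32\operatorname{sech}^2(x/2).
\]
Here $|\mathcal C_\eps(x)|\lesssim\eps^4e^{-a|x|}$ for some $a>0$, and $\mathcal P_\eps$ is periodic and smaller than every power of $\eps$.

\begin{theorem}
For every $T\in(0,\frac13)$ and all small $\eps$, the periodic tail $\mathcal P_\eps$ is not identically zero.
\end{theorem}

\begin{proof}
The function $u=w/\gamma_T$ solves \eqref{eq:u} with $d=1$, $p=2$ and $m=(1-m_T)/\gamma_T=\zeta^2+O(\zeta^4)$. The partial fraction expansion of $\coth$ gives
\[
m_T(\zeta)^2-1=\zeta\tanh\zeta\,\Big(T-\sum_{n\ge1}\frac2{\zeta^2+n^2\pi^2}\Big).
\]
On $(0,\infty)$ the sum decreases from $\frac13$ to $0$, with negative derivative. Hence $Z$ consists of two simple zeros. At infinity, $|m|\to\infty$ while $m''$ is bounded. So Assumptions \ref{ass:1}, \ref{ass:2} and \ref{ass:3} hold.

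If $\mathcal P_\eps$ vanished, then $U=Q+\mathcal C_\eps/(\gamma_T\eps^2)$ would be an $L^2$ solution of \eqref{eq:U} with $\|U-Q\|_\infty\lesssim\eps^2$ and $[U]\lesssim1$. This contradicts Theorem \ref{th:residual}.
\end{proof}

\end{document}
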